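\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,stmaryrd,hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\newcommand\cX{\mathcal{X}}
\newcommand\tg{\mathrm{tan}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\weakto{\rightharpoonup}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
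\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Maxwell's equations with a random maze of\\[2mm]
perfect conductors: Ohm's law without resistors}\\[5mm]
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}{0.87\textwidth}
{\bf Abstract:} We determine the effective interface condition for a
screen of perfectly conducting strips that follow a uniform spanning
tree of a grid with spacing $\eta$. Strips and gaps have the same
width. The electromagnetic energy is conserved for every $\eta>0$. In
the limit $\eta\to0$, however, the screen is a resistor. It carries
the current $\sigma E_\tg$, where
$\sigma^2=(\eps_++\eps_-)(\mu_+^{-1}+\mu_-^{-1})$ depends only on the
two adjacent media. The law is local, deterministic and independent of
the frequency. In vacuum it describes a sheet with half the impedance
of free space, which absorbs one half of every normally incident wave.
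This proves, for the full Maxwell system and a random conductor at its
connectivity threshold, the absorption without loss that Dykhne
predicted for planar networks. The convergence holds in the time
domain for all data of finite energy, and no a priori bound is
assumed.
\end{minipage}
\end{center}

\section{Introduction}

A fine metallic structure along a surface $\Gamma$ acts on long
electromagnetic waves like an interface condition. Let
$\Omega\subset\R^3$ be a domain, let $\Sigma_\eta\subset\Gamma$ be a
perfect conductor with features of size $\eta>0$, and set
$\Omega_\eta:=\Omega\setminus\overline{\Sigma_\eta}$. For a
permittivity $\eps$, a permeability $\mu$ and a frequency $\omega$, the
fields satisfy
\begin{subequations}\label{eq:eta}
\begin{align}
\curl E^\eta&=i\omega\mu H^\eta+f_h&&\text{in }\Omega_\eta\,,\\
\curl H^\eta&=-i\omega\eps E^\eta+f_e&&\text{in }\Omega_\eta\,,\\
E^\eta\times\nu&=0&&\text{on }\partial\Omega_\eta\,.
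\end{align}
\end{subequations}
We also consider the initial value problem, in which $\partial_t$
replaces $-i\omega$.

Periodic wires typically produce a transparent, a polarizing or a
reflecting interface \cite{DH,SW25}. The question is which laws lie
between these extremes. Schweizer and Wiedemann \cite{SW26} answer it
for parallel wires of the critical relative radius
$e^{-\alpha\pi/\eta}$. Assuming a uniform $L^2$-bound for the fields,
they derive for the flux $j$ in perfectly conducting wires the law
$(\omega^2\mu\eps+\partial_1^2)j=-2\eps\alpha^{-1}E_1$. It is lossless
and nonlocal. They point out that it differs from the pointwise
proportionality of current and field which the scalar theory
\cite{CM} suggests.

We show that such a proportionality holds when the wires form a random
maze, and that its coefficient is real and positive. Perfect
conductors thus homogenize to an Ohmic resistor. The geometry contains
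neither a lossy material nor an exponentially small parameter.

\subsection{The effective system}

We choose a spanning tree of the grid $\eta\Z^2$ uniformly at random
and replace each of its edges by a flat conducting strip of width
$\eta/2$. The limit system is
\begin{subequations}\label{eq:limit}
\begin{align}
\curl E&=i\omega\mu H+f_h&&\text{in }\Omega\,,\\
\curl H&=-i\omega\eps E+f_e&&\text{in }\Omega\setminus\overline\Gamma\,,\\
E\times\nu&=0&&\text{on }\partial\Omega\,,\\
e_3\times\llbracket H\rrbracket_\Gamma&=\sigma E_\tg&&\text{on }\Gamma\,.
\label{eq:ohm}
\end{align}
\end{subequations}
Here $E_\tg$ is the tangential part of $E$, and the jump is the upper
trace minus the lower trace. In terms of the values $\eps_\pm,\mu_\pm$
of the coefficients on the two sides of $\Gamma$,
\begin{equation}\label{eq:sigma}
\sigma=\sqrt{(\eps_++\eps_-)\Big(\frac1{\mu_+}+\frac1{\mu_-}\Big)}\,.
\end{equation}

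\smallskip
\paragraph{\em Critical scaling.} The maze finds its critical scale by
itself. A branch of diameter $\ell$ has a length of order
$\eta(\ell/\eta)^{5/4}$. This length is comparable to the wavelength
when $\ell\sim\eta^{1/5}$. Hence every frequency meets resonators whose
size is far above the spacing and far below the wavelength. The energy
that is missing in the limit is stored in oscillations near $\Gamma$.
The branches have dimension $5/4>1$, and for this reason the
oscillations do not transport energy along $\Gamma$. This is why no
tangential derivative appears in \eqref{eq:ohm}.

\smallskip
\paragraph{\em Discussion of the interface condition.} In vacuum we
have $1/\sigma=\frac12\sqrt{\mu_0/\eps_0}$, about $188$ Ohm. At normal
incidence such a sheet transmits one quarter of the energy, reflects
one quarter and absorbs one half. No resistive sheet absorbs more
\cite{Wo}. Two equal plane pulses that arrive from opposite sides are
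absorbed completely, whatever their shape.

The constant is expected from duality. Dykhne \cite{Dy}, using the
symmetry also found by Keller \cite{Ke}, observed that a planar mixture
of inductors and capacitors at its percolation threshold should have a
real conductivity; see \cite{DSZ}, and \cite{SS} for metal films. For
screens, duality is Babinet's principle \cite{Bo}. Closest to our
question is the work of Nakata, Urade, Nakanishi and Kitano
\cite{NUNK}. They show that a periodic self-complementary screen with
square symmetry must have the transmission amplitude $1/2$. Below the
diffraction threshold this contradicts the conservation of energy,
unless the screen contains resistors. Experiments with resistive
contacts and with random contacts are reported in \cite{Ur} and
\cite{Ta}.

For a random screen, duality constrains only averages. It does not
decide whether the missing half of the energy is radiated as a random
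field or is trapped at the screen, and it does not show that an
effective law exists. These are the points that we prove for the maze.
Formula \eqref{eq:sigma} also covers screens on a substrate, for which
Babinet's principle fails.

\subsection{Further literature}

Critically scaled wires in the bulk were homogenized in \cite{BF}.
Dissipation by lossless elements is known from Feynman's infinite
ladder. It has been proved for self-similar circuits, where the
impedance obeys a recursion \cite{AR,Ch}. To our knowledge, there is no
earlier derivation of a dissipative law for a lossless random screen.

Loosely speaking, the maze is a two-phase network of contrast
$\eta^{-2}$ that is observed on $\eta^{-1}$ grid cells. The general
theory of high contrast \cite{AKL} guarantees homogenization beyond
some power of the contrast, which does not cover this regime. We rely
instead on sharp estimates for the spanning tree due to Barlow,
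Croydon, Kumagai, Masson and Lawler \cite{BCK17,BCK21,BM,La}. They are
stated in Appendix \ref{app:tree}. Oscillating test-functions and the
div--curl lemma go back to Murat and Tartar \cite{Tar}. The idea to
combine compactness, locality and asymptotic independence in order to
obtain a deterministic limit is that of Dal Maso and Modica \cite{DM}.
The new tools are cell functions adapted to the tree and a div--curl
lemma on the interface, Lemma \ref{lem:divcurl}.

\subsection{Geometry and notations}\label{sec:geometry}

We identify $\Pi:=\{x_3=0\}$ with $\R^2$. We admit two situations.
Either $\Omega$ is open and convex and
$\Gamma=\Omega\cap\Pi\ne\emptyset$; this includes $\R^3$ and the box of
\cite{SW26}. Or $\Omega$ is any open set and $\Gamma$ is a bounded
Lipschitz domain in $\Pi$ with $\overline\Gamma\subset\Omega$. The
coefficients $\eps$ and $\mu$ are bounded, measurable, real symmetric
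and uniformly positive matrix fields. We assume that, at every
$x\in\Gamma$, they have scalar limits $\eps_\pm(x)$ and $\mu_\pm(x)$
from $\{\pm x_3>0\}$.

Let $\cU$ be the uniform spanning tree of $\Z^2$, that is, the limit in
law of uniformly chosen spanning trees of large squares. We use the
following facts from \cite{BLPS,LP}. The law of $\cU$ is invariant
under the symmetries of the lattice. Almost surely $\cU$ is a tree in
which every vertex $x$ starts exactly one infinite simple path
$\gamma_x$, the \emph{ray} of $x$. The dual edges that do not cross
$\cU$ form a tree $\cU^*$, which has the law of
$\cU+(\frac12,\frac12)$. Regarding the trees as unions of segments, we
set
\[
K:=\cU+(-\tfrac14,\tfrac14)^2\,,\qquad
K^*:=\cU^*+(-\tfrac14,\tfrac14)^2\,,\qquad
\Sigma_\eta:=\Gamma\cap\eta K\,.
\]
Then $K^*=\R^2\setminus\overline K$. The common boundary of $K$ and
$K^*$ is polygonal and has no self-contacts.

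We write $Q_r(z):=z+[-r,r]^2$ and $Q_r:=Q_r(0)$. Balls in $\R^3$ are
denoted by $B_r(x)$ and $B_r$, and $\|\cdot\|_p$ is the norm in
$L^p(\PP)$. For a weakly convergent sequence $F_n\weakto F$ we always
write $\tilde F_n:=F_n-F$.

\subsection{Weak form of the equations}

We equip $\cH:=L^2(\Omega,\C^6)$ with the energy norm,
$\|(E,H)\|^2=\int_\Omega\eps E\cdot\bar E+\mu H\cdot\bar H$. Let
$H_0(\curl,\Omega)$ be the closure of $C_c^\infty(\Omega)^3$ in
$H(\curl,\Omega)$. With traces understood as distributions, we define
\begin{align*}
X_\eta&:=\{E\in H_0(\curl,\Omega)\mid E_\tg=0\text{ on }\Sigma_\eta\}\,,\\
X_0&:=\{E\in H_0(\curl,\Omega)\mid E_\tg|_\Gamma\in L^2(\Gamma)\}\,.
\end{align*}
We set $\cA_0(E,H):=(\eps^{-1}g,-\mu^{-1}\curl E)$ whenever $E\in X_0$
and $H,g\in L^2(\Omega,\C^3)$ satisfy
\begin{equation}\label{eq:weak}
\int_\Omega H\cdot\curl\phi=\int_\Omega g\cdot\phi
+\int_\Gamma\sigma E_\tg\cdot\phi_\tg\qquad\text{for all }\phi\in X_0\,.
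\end{equation}
The operator $\cA_\eta$ is defined in the same way, with $X_\eta$ in
place of $X_0$ and without the last integral. It is skew-adjoint. Its
resolvent depends measurably on $\cU$, being the strong limit of the
resolvents for the conductors $\Sigma_\eta\cap(-L,L)^2$. The operator
$\cA_0$ satisfies
\begin{equation}\label{eq:diss}
\operatorname{Re}(\cA_0u,u)=-\int_\Gamma\sigma|E_\tg|^2
\qquad\text{for }u=(E,H)\,,
\end{equation}
and $s-\cA_0$ is onto for $s>0$ by the Lax--Milgram lemma. Hence
$\cA_0$ generates a contraction semigroup. The weak forms of
\eqref{eq:eta} and \eqref{eq:limit} are $(-i\omega-\cA_\eta)u^\eta=F$
and $(-i\omega-\cA_0)u=F$, where $F:=(-\eps^{-1}f_e,\mu^{-1}f_h)$.

\subsection{Main result}

\begin{theorem}[The maze is a resistive sheet]\label{thm:main}
In the setting of Section \ref{sec:geometry}, and with $\sigma$ from
\eqref{eq:sigma}, the following convergences hold in probability as
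$\eta\to0$.
\begin{enumerate}
\item[(a)] Let $u_0\in\cH$, $u^\eta(t):=e^{t\cA_\eta}u_0$ and
$u(t):=e^{t\cA_0}u_0$. For all $w\in\cH$, $T>0$ and compact sets
$N\subset\Omega\setminus\overline\Gamma$,
\[
\sup_{0\le t\le T}\Big\{|(u^\eta(t)-u(t),w)|
+\|u^\eta(t)-u(t)\|_{L^2(N)}\Big\}\to0\,.
\]
\item[(b)] Let $\operatorname{Im}\omega>0$ and
$f_e,f_h\in L^2(\Omega,\C^3)$. The solutions $u^\eta$ of \eqref{eq:eta}
and $u$ of \eqref{eq:limit} satisfy $(u^\eta-u,w)\to0$ for every
$w\in\cH$.
\item[(c)] Let $\omega$ be real and $f_e,f_h\in L^2(\Omega,\C^3)$.
Suppose that the problem without a screen has no solution in $\cH$ with
$E_\tg=0$ on $\Gamma$. Then the infimum of $\|u^\eta\|$ over all
solutions of \eqref{eq:eta} tends to infinity, where
$\inf\emptyset:=\infty$.
\end{enumerate}
\end{theorem}

By (c), the maze is resonant at every real frequency. A uniform
$L^2$-bound as assumed in \cite{SW26} can hold for it only if the
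sources do not excite the screen at all. The core of the theorem is the
following statement.

\begin{proposition}\label{prop:main}
Every sequence $\eta_n\to0$ has a subsequence with the following
property. There are copies $\cU_n$ of $\cU$ on one probability space
such that, almost surely, the operators $\cA_{\eta_n}$ built from
$\cU_n$ satisfy
$(s-\cA_{\eta_n})^{-1}F\weakto(s-\cA_0)^{-1}F$ for all $s>0$ and
$F\in\cH$.
\end{proposition}

\begin{proof}[Easy parts of the proof: Proposition \ref{prop:main} implies
Theorem \ref{thm:main}]
The limits are deterministic. For (a) and (b) it therefore suffices to
argue along the subsequence and for one realization as in the
proposition. By density we may take
$u_0\in C_c^\infty(\Omega\setminus\Pi)^6$. Then
$\|\cA_\eta u^\eta(t)\|=\|\cA_0u_0\|$, so the functions
$t\mapsto(u^\eta(t),w)$ are uniformly bounded and uniformly Lipschitz.
Their Laplace transforms converge, hence they converge locally
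uniformly to $(u(t),w)$. For arbitrary times $t_n\le T$, the
differences $(\tilde E_n,\tilde H_n)=u^{\eta_n}(t_n)-u(t_n)$ thus tend
weakly to zero. In $\Omega\setminus\overline\Gamma$ their curls are
bounded in $L^2$, and
$\div(\eps\tilde E_n)=\div(\mu\tilde H_n)=0$. By the div--curl lemma,
their energy density tends to zero there as a distribution. This proves
(a), and (b) follows with the Laplace transform.

For (c), let $u^\eta_\delta$ and $u_\delta=(E_\delta,H_\delta)$ be the
solutions for the frequency $\omega+i\delta$, $\delta>0$. The spectral
theorem, (b) and \eqref{eq:diss} give, for every solution $u^\eta$ of
\eqref{eq:eta},
\[
\|u^\eta\|^2\ge\|u_\delta^\eta\|^2
=\frac{\operatorname{Re}(F,u^\eta_\delta)}\delta
\to\frac{\operatorname{Re}(F,u_\delta)}\delta
=\|u_\delta\|^2+\frac1\delta\int_\Gamma\sigma|(E_\delta)_\tg|^2\,.
\]
If the right-hand side were bounded as $\delta\to0$, a weak limit of
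$u_\delta$ would solve the problem without a screen and satisfy
$E_\tg=0$ on $\Gamma$. This was excluded.
\end{proof}

\begin{remark}\upshape
The theorem applies to a maze drawn on a smooth curved surface patch in
isothermal coordinates. The chart extends to a map of three variables
whose differential is conformal on $\Gamma$. It multiplies $\eps_\pm$
and $\mu_\pm$ by the same factor, which leaves \eqref{eq:sigma}
unchanged.

We obtain no rate of convergence, and we treat neither other widths of
the strips nor Bernoulli percolation. For the latter, simulations give
a resistance exponent near $0.98$ \cite{Gr} in place of our $5/4$, and
we do not expect the present mechanism to apply.
\end{remark}

\section{Cell functions for mazes}

From now on all fields are real. On the half-space
$\R^3_+=\{x_3>0\}$ we use the space $V:=H(\curl,\R^3_+)$ and the Green
form
\[
b(E,H):=\int_{\R^3_+}\curl E\cdot H-E\cdot\curl H\,.
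\]
It is antisymmetric, depends only on the tangential traces and
satisfies $b(\phi E,H)=b(E,\phi H)$ for bounded Lipschitz functions
$\phi$. Mollification in $(x_1,x_2)$ shows that
\begin{equation}\label{eq:green}
b(E,H)=\int_\Pi E_\tg\cdot(e_3\times H)
\end{equation}
if both traces are in $L^2(\Pi)$, and that $b(E,H)=0$ if they have
disjoint compact supports. For an open set $G\subset\Pi$ let
\[
V_G:=\{E\in V\mid E_\tg=0\text{ on }G\}\,,\qquad
V_G^\circ:=\{H\in V\mid b(E,H)=0\ \ \forall E\in V_G\}\,.
\]
Both spaces are stable under multiplication by bounded Lipschitz
functions. For the maze,
\begin{equation}\label{eq:babinet}
V_{\eta K}^\circ=V_{\eta K^*}\,,\qquad V_{\eta K^*}^\circ=V_{\eta K}\,.
\end{equation}
Indeed, smooth test-fields give the inclusions ``$\subset$''. For the
converse, localize with a partition of unity. Since $\partial K$ is
Lipschitz, an arbitrarily small tangential translation of one field
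then separates the supports of the two traces.

\subsection{Cell functions adapted to the tree}

We measure the concentration of a function $g$ on $\R^3$ by
\[
[g]_L^2:=\sup\Big\{\rho^{-9/8}\int_{B_\rho(x)}|g|^2\ \Big|\
|x|\le L,\ 0<\rho\le1\Big\}\,.
\]
The exponent $9/8$ lies between the dimension of a straight wire and
that of a branch of $\cU$. For $P\in H^1_0(B_L)$ and $0<\rho\le1$ we
have the following case of the trace inequality of Adams \cite{Ad}:
\begin{equation}\label{eq:adams}
\int|g|^2P^2\le C[g]_L^2\Big(\rho^{1/8}\int|\nabla P|^2
+\rho^{-15/8}\int P^2\Big)\,.
\end{equation}
To verify it, let $B$ be a ball of radius $\rho$ and $P_B$ the mean of
$P$ over $B$. For $x\in B$,
\[
|P(x)-P_B|^2\le C\Big(\int_B\frac{|\nabla P(y)|}{|x-y|^2}\,dy\Big)^2
\le C\rho^{1/16}\int_B\frac{|\nabla P(y)|^2}{|x-y|^{17/16}}\,dy\,.
\]
We use $\int_{B\cap B_L}|g(x)|^2|x-y|^{-17/16}dx\le C[g]_L^2\rho^{1/16}$
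and sum over a covering of $B_L$.

\begin{definition}[Cell functions]\label{def:cell}
Let $G_n\subset\Pi$ be open, $i\in\{1,2\}$ and $L>0$. Locally Lipschitz
maps $U_n\colon\R^3\to\R$ and $A_n\colon\R^3\to\R^3$ are called cell
functions for $(i,L)$ if
\begin{equation}\label{eq:cell}
(e_i+\nabla U_n-A_n)_\tg=0\quad\text{on }G_n\,,
\end{equation}
if $U_n,A_n\to0$ uniformly on $B_L$, and if $[\nabla U_n]_L$ and
$[\nabla A_n]_L$ are bounded. The sequence $G_n$ is called tortuous if,
for all $i$, $L$ and $\delta>0$, there are cell functions with
$\limsup_n[\nabla U_n]_L\le\delta$.
\end{definition}

One may think of $U_n$ as an electric potential and of $A_n$ as a
magnetic vector potential. The parameter $\tau$ in the next statement
trades the energy of the one for that of the other. The proof is given
in Appendix \ref{app:cell}.

\begin{proposition}\label{prop:cell}
Let $i\in\{1,2\}$ and $0<\eta\le\tau\le1$. There are a number
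$\ell\asymp\tau^{4/5}\eta^{1/5}$ and random locally Lipschitz maps
$U^\eta,A^\eta$, supported in $\{|x_3|\le\ell\}$, which satisfy
\eqref{eq:cell} on $\eta K$. For fixed $\tau$ they tend to zero locally
uniformly, in probability. For all $p<\infty$, $x\in\R^3$ and $\rho>0$,
\begin{equation}\label{eq:moments}
\Big\|\int_{B_\rho(x)}\tau^{-1}|\nabla U^\eta|^2
+\tau|\nabla A^\eta|^2\Big\|_p\le C_p\,\rho^{5/4}(\rho+\ell)^{3/4}\,.
\end{equation}
\end{proposition}

We sum \eqref{eq:moments}, raised to the power $p=32$, over dyadic
radii $\rho$ and $C_L\rho^{-3}$ centers. This gives
\begin{equation}\label{eq:morrey}
\mathbb E\,[\nabla U^\eta]_L^2\le C_L\tau\,,\qquad
\mathbb E\,[\nabla A^\eta]_L^2\le C_L\tau^{-1}\,.
\end{equation}

\subsection{A div--curl lemma on the interface}

The next lemma expresses that oscillations along a tortuous conductor
carry no energy flux. The power that enters the interface at a point is
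stored at that point.

\begin{lemma}\label{lem:divcurl}
Let $G_n$ be tortuous. Let $E_n\in V_{G_n}$ and $H_n\in V^\circ_{G_n}$
converge weakly in $V$ to $E$ and $H$. Then, for
$\phi\in C_c^\infty(\R^3)$,
\begin{equation}\label{eq:defect}
b(\phi E,H)=\lim_{n\to\infty}\int_{\R^3_+}\phi\,
\big(\tilde E_n\cdot\curl\tilde H_n-\curl\tilde E_n\cdot\tilde H_n\big)\,.
\end{equation}
Furthermore, all cell functions for $(i,L)$ and all
$\phi\in C_c^\infty(B_L)$ satisfy
\begin{equation}\label{eq:test}
b(\phi e_i,H_n)-b\big(\phi A_n-\nabla(\phi U_n),H_n\big)\to0\,.
\end{equation}
\end{lemma}

Relation \eqref{eq:defect} is local. It suffices that the hypotheses
hold after multiplication by a cut-off function that equals $1$ near
$\supp\phi$.

\begin{proof}
The functionals $j_n:=b(\cdot,H_n)$ are uniformly bounded on $V$ and
vanish on $V_{G_n}$. We call a sequence $(P_n,F_n)$ \emph{admissible}
if it is bounded in $H_0^1(B_L,\R\times\R^3)$ for some $L$ and if
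$\nabla P_n+F_n\in V_{G_n}$. We claim that
\begin{equation}\label{eq:claim}
j_n(P_ne_i)\to b(Pe_i,H)\quad\text{if $(P_n,F_n)$ is admissible and }
P_n\weakto P\,.
\end{equation}
For $i=3$ both sides vanish, so let $i\in\{1,2\}$.

\smallskip{\em Step 1: The case $P=0$.} Choose cell functions with
$\limsup[\nabla U_n]_L\le\delta$. The product rule gives
\[
P_n(e_i-A_n)+\nabla(P_nU_n)+U_nF_n
=P_n(e_i+\nabla U_n-A_n)+U_n(\nabla P_n+F_n)\,.
\]
Both terms on the right belong to $V_{G_n}$. For the first one this
follows by approximating $P_n$ with smooth functions, since the bracket
and its curl are locally bounded. By \eqref{eq:adams} with $\rho=1$, we
have $\limsup\|\nabla(P_nU_n)+U_nF_n\|_V\le C\delta$, with $C$
independent of $\delta$. By \eqref{eq:adams} with small $\rho$ and
Rellich's theorem, $(P_n-P)A_n\to0$ in $H^1$. Applying $j_n$, we find
\begin{equation}\label{eq:step1}
\limsup|j_n(P_ne_i)-j_n(PA_n)|\le C\delta\,.
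\end{equation}
This proves \eqref{eq:claim} for $P=0$.

\smallskip{\em Step 2: Proof of \eqref{eq:test}.} For arbitrary cell
functions and $\phi\in C_c^\infty(B_L)$,
\begin{equation}\label{eq:step2}
\nabla(\phi U_n)+\phi(e_i-A_n)-U_n\nabla\phi
=\phi(e_i+\nabla U_n-A_n)\in V_{G_n}\,.
\end{equation}
Hence $\phi U_n\weakto0$ is the first component of an admissible
sequence, and Step 1 gives $j_n(\phi U_ne_k)\to0$ for all $k$ and
$\phi$. In particular, $j_n(U_n\nabla\phi)\to0$. We apply $j_n$ to
\eqref{eq:step2} and obtain \eqref{eq:test}.

\smallskip{\em Step 3: General $P$.} For the cell functions of Step 1,
\eqref{eq:test} and \eqref{eq:adams} yield
\[
\limsup|j_n(\phi e_i)-j_n(\phi A_n)|\le C\delta\|\phi\|_{H^1}\,.
\]
The functionals of $\phi$ on the left are uniformly bounded on
$H_0^1(B_L)$, so the inequality extends to $\phi=P$. Together with
\eqref{eq:step1} and $j_n(Pe_i)\to b(Pe_i,H)$, this proves
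\eqref{eq:claim}.

\smallskip{\em Step 4: The Poynting vector.} Extend $E_n$ by reflection
to $H(\curl,\R^3)$. Then $E_n=\nabla P_n+F_n$, where
\[
P_n:=-(1-\Delta)^{-1}\div E_n\,,\qquad
F_n:=(1-\Delta)^{-1}(E_n+\curl\curl E_n)
\]
converge weakly in $H^1(\R^3)$. For $\psi\in C_c^\infty(\R^3)^3$, the
sequences $(\psi_iP_n,\psi_iF_n-P_n\nabla\psi_i)$ are admissible. By
\eqref{eq:claim} and Rellich's theorem, we can pass to the limit on the
right-hand side of
\[
\int_{\R^3_+}\psi\cdot(E_n\times H_n)=-b(P_n\psi,H_n)
+\int_{\R^3_+}\psi\cdot(F_n\times H_n)
+P_n(\curl\psi\cdot H_n-\psi\cdot\curl H_n)\,.
\]
Thus the left-hand side tends to $\int_{\R^3_+}\psi\cdot(E\times H)$. We
use this with $\psi=\nabla\phi$ in
\[
0=b(\phi E_n,H_n)=\int_{\R^3_+}\nabla\phi\cdot(E_n\times H_n)
+\phi\,(\curl E_n\cdot H_n-E_n\cdot\curl H_n)
\]
and obtain \eqref{eq:defect}.
\end{proof}

\section{The limit problem in a half-space}\label{sec:half}

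Let $D(E,H):=(\curl H,-\curl E)$. By \eqref{eq:babinet}, a pair in
$V_{\eta K}\times V_{\eta K}^\circ$ has $E_\tg=0$ on the strips and
$H_\tg=0$ on the gaps. We show that this conservative boundary
condition converges to the absorbing condition of Silver and M\"uller.

\begin{theorem}\label{thm:half}
Let $\kappa>0$, and let $u=(E,H)\in C_c^\infty(\R^3)^6$ satisfy
$e_3\times H=E_\tg$ on $\Pi$. Let
$u^\eta\in V_{\eta K}\times V_{\eta K}^\circ$ solve
$(\kappa-D)u^\eta=(\kappa-D)u$ in $\R^3_+$. Then $u^\eta$ is uniformly
bounded in $V^2$, and it converges weakly to $u$ in probability.
\end{theorem}

By scaling we may take $\kappa=1$. For an open set $G\subset\Pi$, the
operator $D$ with domain $V_G\times V_G^\circ$ is skew-adjoint in
$L^2(\R^3_+)^6$. We denote its resolvent $(1-D)^{-1}$, a contraction,
by $\cR_G$.

Let $\eta_n\to0$. We collect the following countably many random
objects.
\begin{itemize}
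\item The tree $\cU$.
\item The numbers $[\nabla U^{\eta_n}]_L$, $[\nabla A^{\eta_n}]_L$ and
$\sup_{B_L}(|U^{\eta_n}|+|A^{\eta_n}|)$, for $i=1,2$ and integers $L$
and $1/\tau$. They are set to zero as long as $\eta_n>\tau$.
\item The measure
$\nu_n:=\sum_i(|\nabla U^{\eta_n}|^2+|\nabla A^{\eta_n}|^2)\,dx$ for
$\tau=1$, in the vague topology.
\item The operators $\cR^Q_n:=\cR_{Q\cap\eta_nK}$, in the weak operator
topology, where $Q$ is an open dyadic square or $Q=\Pi$.
\end{itemize}
Their joint laws are tight in a Polish space. By the theorems of
Prokhorov and Skorokhod, after passing to a subsequence and to copies
$\cU_n$ of the tree, they converge almost surely. We write $G_n$ for
the set $\eta_nK$ built from $\cU_n$. By \eqref{eq:morrey} and Fatou's
lemma, $G_n$ is almost surely tortuous. The same then holds for
$Q\cap G_n$.

The limit $\nu$ of $\nu_n$ is supported in $\Pi$, and
\eqref{eq:moments} gives $\|\nu(B_\rho(x))\|_2\le C\rho^2$. The dyadic
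averages of $\nu$ on $\Pi$ are therefore bounded in
$L^2(\PP\otimes dx_1dx_2)$ over bounded sets. Hence, almost surely,
$\nu$ has a density $\Theta\in L^2_{\rm loc}(\Pi)$.

Let $\cR^Q$ be the limit of $\cR_n^Q$ and $\cL^Q\subset V^2$ its range.
We omit the index if $Q=\Pi$. Every $u\in\cL^Q$ is the weak limit in
$V^2$ of $u_n:=\cR_n^Q(1-D)u$, and $D\tilde u_n=\tilde u_n$. We say that
a smooth function with compact support \emph{sits in $Q$} if its
support meets $\Pi$ only inside $Q$.

\begin{lemma}[The limit law is local]\label{lem:local}
The form $\la u,u'\ra:=b(E,H')$ is symmetric and nonnegative on
$\cL^Q$. Moreover:
\begin{enumerate}
\item[(i)] If $u\in V^2$ satisfies $b(E,H')=b(E',H)$ for all
$u'\in\cL^Q$, then $u\in\cL^Q$.
\item[(ii)] Let $\phi$ sit in $Q$ and let $u\in\cL\cup\cL^Q$. Then
$\phi u\in\cL\cap\cL^Q$ and
$\la\phi u,\phi u\ra\le\sup\phi^2\,\la u,u\ra$.
\end{enumerate}
\end{lemma}

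\begin{proof}
Let $\phi$ sit in $Q$ and let $u,u'\in\cL\cup\cL^Q$. Lemma
\ref{lem:divcurl} gives
\begin{equation}\label{eq:sym}
b(\phi E,H')=\lim\int_{\R^3_+}\phi\,\tilde u_n\cdot\tilde u_n'
=b(\phi E',H)\,.
\end{equation}
For $u,u'\in\cL^Q$ this also holds with $\phi\equiv1$, directly from
$b(E_n,H_n')=0$. The first assertion follows.

In (i) we subtract $\cR^Q(1-D)u$ and may then assume $Du=u$. For
arbitrary $f=(f_1,f_2)$ and $u'=\cR^Qf$ we obtain
$\int_{\R^3_+}f_1\cdot E-f_2\cdot H=b(E,H')-b(E',H)=0$. Hence $u=0$.
The inclusion in (ii) follows from (i) and \eqref{eq:sym}. The
inequality follows from \eqref{eq:sym} for $\phi^2$.
\end{proof}

Let $\cX$ be the Hilbert space obtained from $(\cL,\la\cdot,\cdot\ra)$
by factoring out null vectors and completing. Multiplication by
$\phi\in C_c^\infty(\R^3)$ is a bounded symmetric operator on $\cX$.

\begin{lemma}[The limit law is deterministic]\label{lem:det}
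There is a deterministic number $y\ge0$ such that, almost surely, the
following holds for all $f\in C_c^\infty(\R^3)^3$. The functional
$u\mapsto b(f,H)$ on $\cL$ is represented by an element
$\iota f\in\cX$, and $\|\iota f\|_\cX^2=y\int_\Pi|f_\tg|^2$.
\end{lemma}

\begin{proof}
{\em Step 1: A random coefficient.} Let $\phi\in C_c^\infty(\R^3)$. With
the cell functions for $\tau=1$, set
$W_n:=\phi A_n-\nabla(\phi U_n)$. Then $W_n\weakto0$ in $V$ and
$\limsup\|W_n\|_V^2\le2\int_\Pi\Theta\phi^2$. For $u\in\cL$ we have
$\|\tilde H_n\|_V^2=\int|\tilde u_n|^2\to\la u,u\ra$. Thus
\eqref{eq:test} gives
\[
|b(\phi e_i,H)|^2=\lim|b(W_n,\tilde H_n)|^2
\le2\la u,u\ra\int_\Pi\Theta\phi^2\,.
\]
Hence $\iota f$ exists and depends only on $f_\tg|_\Pi$. Furthermore,
$\iota(\phi f)=\phi\,\iota f$. It follows that
$Y_{ik}(\phi):=\la\iota(\phi e_i),\iota(\chi e_k)\ra$ does not depend on
the choice of a cut-off function $\chi$ with $\chi\phi=\phi$. Locally,
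$Y_{ik}$ is a bounded functional on $L^2(\Pi,\Theta\,dx)$, so it is
given by a function in $L^1_{\rm loc}(\Pi)$. The matrix $Y$ is
symmetric, and
\begin{equation}\label{eq:Y}
\int_\Pi Yf_\tg\cdot f_\tg=\|\iota f\|_\cX^2
=\sup_{u\in\cL}\{2b(f,H)-b(E,H)\}\,.
\end{equation}

{\em Step 2: Independence.} Let $f$ sit in a dyadic square $Q$. Choose
$0\le\phi\le1$ sitting in $Q$ with $\phi f=f$. By Lemma
\ref{lem:local}, the replacement of $u$ by $\phi u$ does not decrease
the expression in braces. Hence the supremum in \eqref{eq:Y} equals the
supremum over $\cL^Q$. It can be taken over a countable set of data
$(1-D)u$, so it is a Borel function of $\cR^Q$. Consequently, the mean
$Y_Q$ of $Y$ over $Q$ is a Borel function of $\cR^Q$.

Let $Q,Q'$ have side $r$ and centers at distance $d$. By Lemma
\ref{lem:mix}, a function of $\cR_n^Q$ and a function of $\cR_n^{Q'}$,
both bounded by $1$, have a covariance of size at most $C(r/d)^2$ for
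large $n$. This passes to the limit for continuous functions, and then
for Borel functions by approximation in $L^2$. Let $Y^r$ equal $Y_Q$ on
each dyadic square $Q$ of side $r$. For a fixed dyadic square $Q'$ we
obtain
\[
\operatorname{Var}\int_{Q'}\arctan Y^r_{ik}
\le C\int_{Q'}\int_{Q'}\min\Big\{1,\frac{r^2}{|x-x'|^2}\Big\}\,dx\,dx'
\to0\qquad\text{as }r\to0\,.
\]
Since $Y^r\to Y$ almost everywhere, all the integrals
$\int_{Q'}\arctan Y_{ik}$ are deterministic, and so is $Y$.

{\em Step 3: Symmetry.} The law of $\cR_n$ is invariant under the
translations in $\eta_n\Z^2$ and under the rotation by $\pi/2$. Hence
the law of $\cR$ is invariant under this rotation and under all
translations of $\Pi$. By \eqref{eq:Y}, the deterministic field $Y$ has
the same invariances. It is therefore a constant multiple of the
identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
By Lemma \ref{lem:det}, the trace $Ju:=e_3\times H|_\Pi$ defines a
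bounded operator $J\colon\cX\to L^2(\Pi,\R^2)$ with $J^*=\iota$ and
$JJ^*=y$. In particular, $\int_\Pi|H_\tg|^2\le y\la u,u\ra$ on $\cL$.

We now use duality. The map $\cS(E,H):=(H,-E)$ commutes with $D$ and
preserves $b(E,H)$. By \eqref{eq:babinet},
$\cS\cR_{\eta K}\cS^{-1}=\cR_{\eta K^*}$. Since $K^*$ has the law of
$K+(\frac12,\frac12)$, the operators $\cS\cR\cS^{-1}$ and $\cR$ have
the same law. Almost sure properties of $\cL$ thus hold also for
$\cS\cL$. We conclude that $\int_\Pi|E_\tg|^2\le y\la u,u\ra$ on $\cL$.

If $y$ were zero, all traces of elements of $\cL$ would vanish. Lemma
\ref{lem:local}\,(i) would then give $\cL=V^2$, which is absurd. Hence
$y>0$, and $J$ is onto. By \eqref{eq:green},
\[
\|u\|_\cX^2=\int_\Pi E_\tg\cdot Ju\le\sqrt y\,\|u\|_\cX\|Ju\|_{L^2}
\qquad\text{for }u\in\cL\,.
\]
Therefore $J$ is injective on $\cX$, and $J^*J=y$. For $u,u'\in\cL$
this yields
\[
y\int_\Pi E_\tg\cdot Ju'=y\la u,u'\ra=\int_\Pi Ju\cdot Ju'\,.
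\]
Since $J\cL$ is dense, $e_3\times H=yE_\tg$ holds on $\cL$. The same
law for $\cS\cL$ reads $-e_3\times E=yH_\tg$. Together they give
$E_\tg=y^2E_\tg$, and hence $y=1$.

The pair $u$ of the theorem now belongs to $\cL$ by Lemma
\ref{lem:local}\,(i). Thus $\cR_n(1-D)u\weakto u$ almost surely. Since
the original sequence $\eta_n$ was arbitrary, the theorem follows.
\end{proof}

\section{The limit problem for general media}

We prove Proposition \ref{prop:main} by using the fields of Theorem
\ref{thm:half} as test-functions. We take the subsequence and the
copies $\cU_n$ of Section \ref{sec:half}. For $i\in\{1,2\}$ and integer
$L$, fix a pair $(\Phi,\Psi)$ as in Theorem \ref{thm:half} with
$\Phi=e_3\times\Psi=e_i$ on $B_L$. Along a further subsequence, almost
surely, the associated fields
$(\Phi_n,\Psi_n)\in V_{G_n}\times V_{G_n}^\circ$ converge weakly to
$(\Phi,\Psi)$ for all $i$, $L$ and rational $\kappa>0$. They satisfy
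\[
\curl\tilde\Phi_n=-\kappa\tilde\Psi_n\,,\qquad
\curl\tilde\Psi_n=\kappa\tilde\Phi_n\,.
\]
We fix such a realization for which $G_n$ is tortuous.

Let $s>0$, $F=(F_1,F_2)$ and
$(E_n,H_n):=(s-\cA_{\eta_n})^{-1}F$. These fields are bounded in $\cH$.
It suffices to identify the limit $(E,H)$ of a weakly convergent
subsequence. We may assume that
$(|\tilde E_n|^2+|\tilde H_n|^2)\,dx$ converges vaguely to a finite
measure $m$. Clearly $E\in H_0(\curl,\Omega)$ and
$\curl E=\mu(F_2-sH)$. In $\Omega\setminus\overline\Gamma$ we have
$\curl H=g:=\eps(sE-F_1)$.

\begin{lemma}[The interface condition]\label{lem:interface}
The distributions $E_\tg$ and
$j:=e_3\times\llbracket H\rrbracket_\Gamma$ belong to $L^2(\Gamma)$,
and $j=\sigma E_\tg$.
\end{lemma}

\begin{proof}
{\em Step 1: Four identities.} We fold the lower side upwards. With
$\varsigma:=\operatorname{diag}(1,1,-1)$ and for $x_3>0$, we set
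\[
(E^+,H^+)(x):=(E,H)(x)\,,\qquad
(E^-,H^-)(x):=(\varsigma E,-\varsigma H)(\varsigma x)\,,
\]
and likewise for $E_n,H_n$. We also set $\eps^+:=\eps$ and
$\eps^-(x):=\varsigma\eps(\varsigma x)\varsigma$, and likewise for
$\mu$. Then $\curl\tilde E_n^\pm=-s\mu^\pm\tilde H_n^\pm$,
$\curl\tilde H_n^\pm=s\eps^\pm\tilde E_n^\pm$ and
$j=e_3\times(H^++H^-)$.

Let $\chi\in C_c^\infty(\Omega\cap\varsigma\Omega)$ sit in $\Gamma$.
Then $\chi E_n^\pm\in V_{G_n}$. For $W\in V_{G_n}$, the extension of
$\chi W$ by reflection belongs to $X_{\eta_n}$. Using it as a
test-function, we find $\chi(H_n^++H_n^-)\in V_{G_n}^\circ$. We can
therefore apply Lemma \ref{lem:divcurl} for every
$\phi\in C_c^\infty(\Omega\cap\varsigma\Omega\cap B_L)$ that sits in
$\Gamma$. With all volume integrals taken over $\R^3_+$, it gives
\begin{align}
\int_\Gamma\phi^2&=\kappa\lim\int\phi^2
\big(|\tilde\Phi_n|^2+|\tilde\Psi_n|^2\big)\,,\label{eq:I1}\\
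\la j_i,\phi\ra&=\lim\sum_\pm\int\phi\,\big(s\,\tilde\Phi_n\cdot
\eps^\pm\tilde E_n^\pm+\kappa\,\tilde\Psi_n\cdot\tilde H_n^\pm\big)\,,
\label{eq:I2}\\
\la E_i,\phi\ra&=\lim\int\phi\,\big(\kappa\,\tilde\Phi_n\cdot
\tilde E_n^\pm+s\,\tilde\Psi_n\cdot\mu^\pm\tilde H_n^\pm\big)
\quad\text{for both signs}\,.\label{eq:I3}
\end{align}
Here the brackets denote the action of distributions on $\Gamma$. In
addition,
\begin{equation}\label{eq:I4}
\int\phi\,\tilde\Phi_n\cdot(\tilde E_n^+-\tilde E_n^-)\to0\,.
\end{equation}
Indeed, $\phi(\tilde E_n^+-\tilde E_n^-)$ has zero tangential trace, so
its extension by zero is bounded in $H(\curl,\R^3)$. The other factor
is $\kappa^{-1}\curl\tilde\Psi_n$, and $\tilde\Psi_n$ extends by
reflection. Thus \eqref{eq:I4} follows from the classical div--curl
lemma.

We take $\kappa=1$ and apply the Cauchy--Schwarz inequality in
\eqref{eq:I2} and \eqref{eq:I3}. With \eqref{eq:I1}, we obtain
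$|\la j_i,\phi\ra|+|\la E_i,\phi\ra|\le C\|\phi\|_{L^2(\Gamma)}$, where
$C$ does not depend on $\phi$ or $L$. Hence $j,E_\tg\in L^2(\Gamma)$.

\smallskip{\em Step 2: The choice of $\kappa$.} Fix $x\in\Gamma$, and
set $a:=\eps_++\eps_-$ and $c:=\mu_+^{-1}+\mu_-^{-1}$, evaluated at
$x$. Let $\phi$ be supported in a small ball $B_\rho(x)$. Along a
subsequence, the limits
\[
\alpha:=\lim\int\phi\,\tilde\Phi_n\cdot\tilde E_n^\pm\,,\qquad
\beta_\pm:=\lim\int\phi\,\tilde\Psi_n\cdot\tilde H_n^\pm
\]
exist, and $\alpha$ is independent of the sign by \eqref{eq:I4}. By
\eqref{eq:I1}, they are bounded by $\kappa^{-1/2}\zeta$, where
$\zeta:=\|\phi\|_{L^2(\Gamma)}\,m(B_\rho(x))^{1/2}$. We freeze the
coefficients in \eqref{eq:I2} and \eqref{eq:I3} and find
\[
\la j_i,\phi\ra=sa\alpha+\kappa(\beta_++\beta_-)+o(1)\zeta\,,\qquad
\la E_i,\phi\ra=\kappa\alpha+s\mu_\pm\beta_\pm+o(1)\zeta\,.
\]
The factors $o(1)$ vanish as $\rho\to0$, uniformly in $\phi$ and
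locally uniformly in $\kappa>0$. Elimination of $\beta_\pm$ gives
\[
\la j_i,\phi\ra-\frac{\kappa c}s\la E_i,\phi\ra
=\Big(sa-\frac{\kappa^2c}s\Big)\alpha+o(1)\zeta\,.
\]
Let $\kappa\to s\sqrt{a/c}$ through rational numbers. The bracket on
the right tends to zero, and $\kappa c/s\to\sqrt{ac}=\sigma(x)$. The
supremum over $\phi$ yields
\[
\int_{\Gamma\cap B_\rho(x)}|j-\sigma(x)E_\tg|^2\le o(1)\,m(B_\rho(x))\,.
\]
The projection of $m$ to $\Pi$ has a finite density almost everywhere.
Hence $m(B_\rho(x))=O(\rho^2)$ for almost every $x\in\Gamma$, and the
claim follows at Lebesgue points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemma \ref{lem:interface}, $E\in X_0$, and \eqref{eq:weak} holds for
all $\phi\in C_c^\infty(\Omega\setminus\partial\Gamma)^3$, where
$\partial\Gamma$ is the boundary in $\Pi$. Both sides are continuous in
$\phi$ for the $H^1$-norm, and the Lipschitz curve $\partial\Gamma$ has
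zero capacity. Hence \eqref{eq:weak} holds for all
$\phi\in C_c^\infty(\Omega)^3$.

It remains to see that these fields are dense in $X_0$. Let first
$\Omega$ be convex and $\Gamma=\Omega\cap\Pi$. The trace of the
extension of $\phi\in X_0$ by zero lies in $L^2(\Pi)$, since
$\partial\Gamma$ supports no nonzero element of $H^{-1/2}(\Pi)$. A
cut-off at infinity and a contraction towards a point of $\Gamma$ make
the support compact in $\Omega$. If instead
$\overline\Gamma\subset\Omega$, only the part of $\phi$ near
$\overline\Gamma$ needs attention. A partition of unity and small
outward translations give fields whose traces are square integrable in
a neighborhood of $\overline\Gamma$. In both cases we then mollify in
$(x_1,x_2)$. Afterwards the tangential components are of class $H^1$,
and we can mollify in $x_3$. Thus $(E,H)=(s-\cA_0)^{-1}F$.
\end{proof}

\appendix

\section{Properties of the cell functions}\label{app:cell}

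We prove Proposition \ref{prop:cell}. We work in lattice units and use
the maximum norm on $\Z^2$. Let $S_z(r,R)$ be the event that the ray of
some vertex outside $Q_R(z)$ meets $Q_r(z)$. For powers of two
$1\le r\le R\le k$, set
\[
N_k(r,R):=\#\{z\in r\Z^2\cap Q_k\mid S_z(3r,R)\text{ holds}\}\,.
\]
A star denotes the same objects for the tree $\cU^*-(\frac12,\frac12)$.
Lemma \ref{lem:count} provides, for every $p<\infty$, a number $c_p>0$
with
\begin{equation}\label{eq:count}
\|N_k(r,R)\|_p\le C_p\,k^2R^{-3/4}r^{-1-c_p}\,.
\end{equation}
Let $M$ be the smallest power of two with $\eta M^{5/4}\ge\tau$. We set
$\ell:=\eta M$ and $T:=\lceil M^{5/4}\rceil$.

\smallskip{\em Step 1: A coordinate that varies slowly along the tree.}
Let $\cB$ be the set of vertices $x$ for which
$\{y\mid x\in\gamma_y\}$ has a diameter larger than $2M$. A ray that
has entered $\cB$ stays in $\cB$, and $x\in\cB$ implies $S_x(0,M)$. The
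first vertex $\hat x$ of $\gamma_x$ in $\cB$ satisfies
$|\hat x-x|\le2M+1$. With $\gamma_x(t)$ the $t$-th vertex of the ray, we
define
\[
v(x):=\frac1T\sum_{t=0}^{T-1}\gamma_{\hat x}(t)\cdot e_i\,.
\]
The increment $v(\gamma_x(1))-v(x)$ vanishes for $x\notin\cB$. For
$x\in\cB$ it equals $(\gamma_x(T)-x)\cdot e_i/T$.

Let $\Lambda\ge1$ be the smallest number with the following two
properties. First, $|\gamma_x(t)-x|\le\Lambda M$ for $x\in Q_{20M}$ and
$t\le T$. Second, every path $\gamma\subset Q_{20M}$ of $\cU$ has length
at most $\Lambda M^{1/4}\diam\gamma$. We claim that
$\|\Lambda\|_p\le C_p$. We use the variables $\Lambda_k$ of (T1) in
Appendix \ref{app:tree}. If the first property fails for an integer
$\lambda$, then $\Lambda_{\lambda M}\ge\lambda^{5/4}/2$. The second
holds with the maximum of $(k/M)^{1/4}\Lambda_k$, taken over dyadic
$k\le40M$ and $C(M/k)^2$ translates of $\Lambda_k$. For $p>8$, the
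$p$-th moment of this maximum is at most
$C_p\sum_k(k/M)^{p/4-2}\le C_p$. This proves the claim.

On $Q_{10M}$ we have $|v(x)-x_i|\le C\Lambda M$, and the increments of
$v$ along $\cU$ are bounded by $\Lambda M^{-1/4}$.

\smallskip{\em Step 2: Oscillation across the gaps.} For dyadic
$r\le M$ and $z\in r\Z^2\cap Q_M$ we claim
\begin{equation}\label{eq:osc}
\big(\Lambda r+\osc_{Q_{3r}(z)}v\big)^2\le C\Lambda^4
\sum_{r\le R\le M}R^2\,\mathbf 1_{S^*_z(3r,R)}\,,
\end{equation}
where the sum runs over dyadic $R$. The event with $R=r$ always holds.
Let $R$ be the largest value in the sum for which it holds. If $R=M$,
we use $|v(x)-x_i|\le C\Lambda M$. Otherwise $S_z^*(3r,2R)$ fails. An
edge $e\notin\cU$ in $Q_{3r}(z)$ closes a cycle with the tree path
between its endpoints. The dual edge of $e$ is the only edge of $\cU^*$
that crosses this cycle. Hence the dual rays of all enclosed faces pass
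through it, and the cycle lies in $Q_{2R+1}(z)$. Consequently, any two
vertices of $Q_{3r}(z)$ are joined by a tree path in $Q_{2R+1}(z)$. Its
length is at most $C\Lambda M^{1/4}R$, so the oscillation is at most
$C\Lambda^2R$. This proves \eqref{eq:osc}.

\smallskip{\em Step 3: Extension to $\R^3$.} Choose
$\chi\in C_c^\infty((-\frac23,\frac23),[0,1])$ with
$\sum_{k\in\Z}\chi(\cdot-k)=1$. Then $\chi=1$ on
$[-\frac13,\frac13]$. For $y'=(y_1,y_2)$ set
\[
\bar v(y'):=\sum_{x\in\Z^2}v(x)\chi(y_1-x_1)\chi(y_2-x_2)\,.
\]
With an edge $e=(x,x+e_1)$ we associate the smooth field
\[
a_e(y'):=\big(v(x)-v(x+e_1)\big)\,\mathbf 1_{\{y_1>x_1\}}\,
\chi'(y_1-x_1)\chi(y_2-x_2)\,e_1\,,
\]
and analogously for edges in direction $e_2$. The support of $a_e$
meets $K$ only in the strip of $e$. Therefore
$a:=\sum_{e\in\cU}a_e$ equals $\nabla\bar v$ on $K$. With a standard
planar mollifier $\varrho_h$ of radius $h$, we define
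\[
U(y):=\chi(y_3/M)\big((\varrho_{|y_3|}*\bar v)(y')-y_i\big)\,,\qquad
A(y):=\chi(y_3)\,a(y')\,.
\]
These fields are locally Lipschitz, their law is invariant under
$\Z^2$, and they satisfy \eqref{eq:cell} on $K$. We set
$U^\eta(x):=\eta U(x/\eta)$ and $A^\eta(x):=A(x/\eta)$. Above $Q_\ell$
we have $|U^\eta|\le C\Lambda\ell$ and $|A^\eta|\le C\Lambda M^{-1/4}$.
For fixed $\tau$, both $\ell$ and $1/M$ are comparable to positive
powers of $\eta$. A union bound over $C_L\ell^{-2}$ squares gives the
locally uniform convergence.

\smallskip{\em Step 4: Energy estimates.} Let $k\le M$ be dyadic. We
cover $Q_k\times[-k,k]$ by the sets
$W=Q_r(z)\times\{r/2<|y_3|\le r\}$, with dyadic $1\le r\le k$ and
$z\in r\Z^2\cap Q_k$. For $r=1$ we include all $|y_3|\le1$. On $W$ we
have $|\nabla U|\le C(\Lambda+r^{-1}\osc_{Q_{3r}(z)}v)$. Hence
\eqref{eq:osc} gives
\[
\sum_W|W|\sup_W|\nabla U|^2\le C\Lambda^4\sum_{r\le k}\
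\sum_{r\le R\le M}rR^2N_k^*(r,\min\{R,k\})\,.
\]
The field $A$ vanishes at distances larger than $2$ from $\cB$, so
\[
\sum_W|W|\sup_W|\nabla A|^2\le C\Lambda^2M^{-1/2}N_{4k}(1,k)\,.
\]
We apply H\"older's inequality and \eqref{eq:count}. The sum over $r$
converges because $c_p>0$. The $L^p(\PP)$-norms of the two expressions
are thus bounded by $C_pM^2k^{5/4}$ and $C_pM^{-1/2}k^{5/4}$. The
rescaling multiplies them by $\eta^3$ and $\eta$. With $\rho=\eta k$
and $\eta M^{5/4}\asymp\tau$, they become
\[
C_p\,\tau\,\rho^{5/4}\ell^{3/4}\qquad\text{and}\qquad
C_p\,\tau^{-1}\rho^{5/4}\ell^{3/4}\,.
\]
This is \eqref{eq:moments} for balls centered on $\Pi$ with
$\eta\le\rho\le\ell$. For $\rho>\ell$ we add $C(\rho/\ell)^2$ such
estimates. For a general ball, let $h:=\max\{|x_3|,\eta\}$. If
$\rho\ge h/4$, it lies in a ball of radius $5\rho$ centered on $\Pi$.
If $\rho<h/4$, it meets only sets $W$ with $r\asymp h$. Since we have
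estimated suprema over these sets, the bound for the radius $h$ holds
with the additional factor $C(\rho/h)^3$. This implies
\eqref{eq:moments}. \qed

\section{Estimates for the spanning tree}\label{app:tree}

We quote three results. They use Lawler's sharp form \cite{La} of the
growth exponent $5/4$. The constants are universal.

\begin{enumerate}
\item[(T1)] Let $\Lambda_k$ be the smallest $\lambda\ge1$ such that
every path of $\cU$ in $Q_{30k}$ with diameter at least $k$ has a
length between $\lambda^{-1}k^{5/4}$ and $\lambda k^{5/4}$. Then
$\PP(\Lambda_k>\lambda)\le Ce^{-c\sqrt\lambda}$. This is
\cite[Lemma 2.4]{BCK21}, applied to $Q_{60k}$.
\item[(T2)] Let $0<\delta\le1$. Let $Z\subset\Z^2$ be a finite set such
that every vertex of $Q_{8k}$ has Euclidean distance at most
$8\delta k$ from $Z$, and let $\cU_Z$ be the subtree of $\cU$ spanned
by $Z$. With probability at least $1-Ce^{-c\delta^{-1/3}}$, the tree
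path from each vertex of $Q_{2k}$ to $\cU_Z$ has diameter at most
$8\sqrt\delta\,k$. This is \cite[Lemma 2.3]{BCK17} with Wilson's
algorithm.
\item[(T3)] For $z,z'\in Q_{8k}$, the set
$(\gamma_z\setminus\gamma_{z'})\cap Q_k$ has more than
$\lambda k^{5/4}$ vertices with probability at most $2e^{-c\lambda}$.
This is \cite[Theorem 2.2\,(1)]{BM} for the loop-erased walk from $z$
in $\Z^2\setminus\gamma_{z'}$.
\end{enumerate}

\begin{lemma}[Mixing]\label{lem:mix}
Let the event $F$ depend only on the edges that are not contained in
$Q_R$, and let $G$ depend only on the edges in $Q_r$, $r\ge1$. Then
\[
|\PP(F\cap G)-\PP(F)\PP(G)|\le C(r/R)^2\,\PP(F)\,.
\]
\end{lemma}

\begin{proof}
We may assume $8r\le R$. It suffices to consider cylinder events and
the uniform spanning tree of a large square. Given the outer edges, the
inner edges form a uniform spanning tree of $Q_R$ in which some
boundary vertices are identified. By the Feder--Mihail inequality and
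Strassen's theorem \cite[Chapters 4 and 10]{LP}, this tree can be
coupled so that it is contained in the free tree (no identification)
and contains the wired tree (the whole boundary identified). Hence the
conditional laws on $Q_r$ differ in total variation by at most
$2\sum_{e\subset Q_r}(p^{\rm f}_e-p_e^{\rm w})$, where $p_e^{\rm f}$ and
$p_e^{\rm w}$ are the free and the wired probability of the edge $e$.

By Kirchhoff's formula, these probabilities are effective resistances.
Let $w$ be the potential of a unit current between the ends of $e$ in
$\Z^2$. Its drop along $e$ and its Dirichlet energy both equal $1/2$.
At distance $d$ from $e$ we have $|w|\le C/d$ and
$|\nabla w|\le C/d^2$. Cutting off $w$ between $Q_{R/4}$ and $Q_{R/2}$
adds at most $CR^{-2}$ to the energy. Dirichlet's principle gives
$p_e^{\rm w}\ge\frac12-CR^{-2}$. The dual of the free tree is a wired
tree, so $p_e^{\rm f}\le\frac12+CR^{-2}$. The claim follows.
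\end{proof}

\begin{lemma}[Long branches are sparse]\label{lem:count}
Estimate \eqref{eq:count} holds.
\end{lemma}

\begin{proof}
{\em Step 1: Vertices.} Let $n_R$ be the number of vertices $x\in Q_R$
for which $S_x(0,R)$ holds. We apply (T2) with $k=R$, with
$\delta<1/64$ and with a set $Z\subset Q_{8R}$ of at most
$C\delta^{-2}$ points that contains $0$. A vertex $x$ counted in $n_R$
starts two paths to $\partial Q_R(x)$ that are disjoint apart from $x$.
If $x\notin\cU_Z$, then the path from one of their endpoints to $\cU_Z$
passes through $x$ and has diameter at least $R$. On the event of (T2),
we thus have $n_R\le\#(\cU_Z\cap Q_R)$.

The tree $\cU_Z$ is the union of the paths from $0$ to the points
$z\in Z$. Up to one vertex, such a path consists of
$\gamma_z\setminus\gamma_0$ and $\gamma_0\setminus\gamma_z$. With (T3)
for $\lambda=1/\delta$, we find
\[
\PP(n_R>C\delta^{-3}R^{5/4})\le Ce^{-c\delta^{-1/3}}
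+C\delta^{-2}e^{-c/\delta}\,.
\]
Using translation invariance for the second claim, we conclude
\begin{equation}\label{eq:vertices}
\|n_R\|_p\le C_pR^{5/4}\,,\qquad\PP(S_0(0,R))\le CR^{-3/4}\,.
\end{equation}

{\em Step 2: Squares.} Fix $R$ and set $q(r):=\PP(S_0(r,R))$. We claim
that $q(r)\le C(r/R)^{3/4}$ for integers $r\ge1$. Only $4r\le R$ has to
be considered. Let $L$ be a large integer, and let $G$ be the event
that every path of $\cU$ in $Q_{2r}$ with diameter at least $r$ has
length at least $r^{5/4}/\lambda$. By (T1), we can choose
$\lambda=\lambda(L)$ with $\PP(G^c)\le L^{-2}$.

On $S_0(r,R)\cap G$, at least $r^{5/4}/\lambda$ vertices $x\in Q_{2r}$
satisfy $S_x(0,R/2)$. By \eqref{eq:vertices} and Markov's inequality,
this has probability at most $C\lambda(r/R)^{3/4}$. The larger event
$S_0(Lr,R)$ says that some vertex outside $Q_R$ is not in an infinite
component of $\cU\setminus Q_{Lr}$. It does not depend on the edges in
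$Q_{Lr}$. Lemma \ref{lem:mix}, applied to this event and to $G^c$,
therefore gives
\[
q(r)\le C\lambda(r/R)^{3/4}+CL^{-2}q(Lr)\,.
\]
The finite number $q^*:=\sup_{r\ge1}(R/r)^{3/4}q(r)$ thus satisfies
$q^*\le C\lambda+CL^{-5/4}q^*$. A large fixed $L$ proves the claim.

{\em Step 3: Interpolation.} For $R<8r$, \eqref{eq:count} follows from
$N_k(r,R)\le C(k/r)^2$. Let $R\ge8r$. Step 2 gives
\[
\|N_k(r,R)\|_1\le Ck^2R^{-3/4}r^{-5/4}\,.
\]
For each $z$ counted in $N_k(r,R)$, at least $r$ vertices
$x\in Q_{4r}(z)$ satisfy $S_x(0,R/2)$. These squares have bounded
overlap. We cover $Q_{5k}$ by $C(k/R)^2$ translates of $Q_{R/2}$ and
obtain from \eqref{eq:vertices}
\[
\|N_k(r,R)\|_{2p}\le C_pk^2R^{-3/4}r^{-1}\,.
\]
H\"older's inequality between the two bounds gives \eqref{eq:count}.
\end{proof}

\end{document}
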